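\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conc}[thm]{Conclusion}

\def\fpbar{\overline{\mathbb F}_p}
\def\Fq{\mathbb F_q}
\def\Qp{\mathbb Q_p}
\def\OF{\mathcal O_F}
\def\indkzg{\mathrm{ind}^G_{KZ}}
\def\m{\mathfrak m}
\def\sgn{\mathrm{sgn}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Relations defining supersingular representations]{On the relations defining holonomic supersingular representations of $\mathrm{GL}_2(F)$ for $F\neq\Qp$}
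\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd and let $F\neq\Qp$ be a finite extension of $\Qp$. We study the irreducible admissible supersingular representations $V$ of $\mathrm{GL}_2(F)$ of Gelfand--Kirillov dimension at most $[F:\Qp]$, which is the size found in the mod $p$ cohomology of Shimura curves. We show that a mod $p$ analogue of the formal degree of $V$ is positive. It follows that infinitely many relations of every Serre weight with the central character of $V$ are needed to obtain $V$ from the universal supersingular module. We then prove that $V$ is never determined by its $\mathrm{GL}_2(\OF)$-socle together with finitely many relations. We also prove that the direct sum of the socles of finitely many such representations, with a common central character, is the socle of a single irreducible supersingular representation. No assumption is made on ramification or on genericity.
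\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $F/\Qp$ an extension of degree $d=ef$, with ring of integers $\OF$, uniformizer $\varpi$ and residue field $\Fq$, $q=p^f$. Put $G=\mathrm{GL}_2(F)$ and $K=\mathrm{GL}_2(\OF)$, and let $Z$ be the center of $G$. Following Barthel and Livn\'e \cite{BL}, a smooth irreducible $\fpbar$-representation of $G$ is called supersingular if, up to twist, it is a quotient of a universal module $\indkzg\sigma/(T)$. For $F=\Qp$ the universal modules are irreducible \cite{B}. For other fields they are too large, and one would like to know which relations cut out the representations of the mod $p$ Langlands correspondence.

These representations should have as $K$-socle the Serre weights $W(\bar\rho)$ of a Galois representation $\bar\rho$. Hendel \cite{He} used this requirement to find relations, and obtained a quotient $U_{\bar\rho}$ of the universal module through which all supersingular representations with that socle factor. The socle does not suffice to single out one representation \cite{BP}, and neither does the diagram of Breuil and Pa\v sk\=unas \cite{Hu1}. Finitely many relations alone do not suffice either, since supersingular representations are not finitely presented when $F\ne\Qp$ \cite{Schr,Wu}. However, prescribing the socle imposes infinitely many relations. These results therefore leave open whether the socle and a finite amount of further data determine the representation.

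We show that they never do, for any $F\neq\Qp$ and any supersingular representation of the size that occurs in cohomology. The reason is that the non-finite presentation theorem holds for such representations one Serre weight at a time.

\subsection{Overview and main results}
All representations are smooth, over $\fpbar$, and have a fixed central character $\zeta$. After an unramified twist we assume $\zeta(\varpi)=1$. Injectivity and $\Ext$ groups refer to categories of such representations, and Serre weights are always assumed compatible with $\zeta$. Let $I\subset K$ be the upper Iwahori subgroup, and put $\beta=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$ and $K_m=1+\varpi^m\mathrm M_2(\OF)$.

We call an admissible representation $V$ of $G$ \emph{holonomic} if its Gelfand--Kirillov dimension is at most $d$, that is, if $\dim V^{K_m}=O(q^m)$. The non-Eisenstein Hecke eigenspaces in the mod $p$ cohomology of Shimura curves, and hence their subquotients, are holonomic. This was proved for unramified $F$ under genericity assumptions in \cite{BHHMS1,HW}, and for general $F$ by Sorgdrager \cite{So}; see also \cite{Zh,DLLM}.

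\begin{defn}\label{def:chi}
Let $V$ be a representation of $G$ and $B\subset V$ a finite-dimensional $K$-stable subspace. Put
\[
B^\flat=B\cap\beta B,\qquad B^+=B+\sum_{g\in K}g\beta B,\qquad
\chi(B)=\frac{q+1}{2}\dim B^\flat-\dim B,
\]
\[
R(B)=\ker\big(\Ind_I^K(\beta B/B^\flat)\twoheadrightarrow B^+/B\big),\qquad
C(B)=(B^+)^\flat/(B+\beta B).
\]
If $V$ is generated by a Serre weight $\sigma\subset V$, we write $B_0=\sigma$, $B_{n+1}=B_n^+$, $R_n=R(B_n)$ and $C_n=C(B_n)$.
\end{defn}

Thus $B_n$ is the image of the functions in $\indkzg\sigma$ supported in the ball of radius $n$ of the Bruhat--Tits tree. The modules $R_n$ and $C_n$ record the new relations of diameter $2n+2$ and $2n+3$, centered at a vertex and at an edge respectively.

For a complex supercuspidal representation and large $m$, the number $\chi(V^{K_m})$ is a negative multiple of the formal degree (cf.\ \cite{SS}). For a principal series it is zero. Our basic result is that for supersingular representations $\chi$ takes large positive values.

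\begin{thm}\label{thm:A}
Let $F\neq\Qp$ and let $V$ be an irreducible holonomic supersingular representation. There is $c>0$ such that for infinitely many $m$ some $K$-stable subspace $B\subset V^{K_m}$ satisfies $\chi(B)\geq c\dim V^{K_m}$.
\end{thm}

The proof is in Section \ref{sec:pos}. If the conclusion fails, a dimension count shows that $V^{K_m}$ almost splits along the branches of the tree. This disconnects the characteristic variety of $V$ away from the origin. Since $d\geq2$, the double dual of $V$ then splits exactly, and is parabolically induced.

We also show that large subspaces of $V$ contain the Serre weights in asymptotically fixed proportions. Together with Theorem \ref{thm:A} this gives the following.

\begin{thm}\label{thm:B}
Let $F$ and $V$ be as in Theorem \ref{thm:A}, and let $\sigma\subset V$ be a Serre weight.
\begin{enumerate}
\item Every Serre weight is a constituent of $R_n\oplus\Ind_I^KC_n$ for infinitely many $n$.
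\item If $\Omega\ne0$ is an admissible representation of $G$ which is injective as a representation of $KZ$, then $\Ext^1_G(V,\Omega)$ is infinite-dimensional.
\end{enumerate}
\end{thm}

In particular, infinitely many relations can be altered by a vector of a given injective representation. Doing so leaves the socle unchanged, and leads to our main theorem, proved in Section \ref{sec:quot}.

\begin{thm}\label{thm:C}
Let $F\neq\Qp$.
\begin{enumerate}
\item Let $V$ be an irreducible holonomic quotient of $\indkzg\sigma/(T)$, and let $L$ be a finitely generated subrepresentation of $\ker(\indkzg\sigma\to V)$. Then $\indkzg\sigma/L$ has infinitely many pairwise non-isomorphic irreducible admissible supersingular quotients whose $K$-socle is isomorphic to $\soc_KV$.
\item Let $V_1,\dots,V_r$ be irreducible holonomic supersingular representations with the same central character, not necessarily distinct. There is an irreducible admissible supersingular representation with $K$-socle $\bigoplus_i\soc_KV_i$.
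\end{enumerate}
\end{thm}

For example, let $F\neq\Qp$ be unramified, let $\bar\rho$ be irreducible and generic, and let $\pi(\bar\rho)$ be an associated Hecke eigenspace of multiplicity one as in \cite{BHHMS2}. It is irreducible, supersingular and holonomic, with socle $\bigoplus_{\sigma\in W(\bar\rho)}\sigma$. By (1), dividing $U_{\bar\rho}$ by finitely many further relations of $\pi(\bar\rho)$ always leaves infinitely many irreducible quotients with this socle. By (2), the weights of any finite list of such $\bar\rho$ with the same determinant form the socle of one irreducible representation.

The closest earlier results are the theorems of Schraen \cite{Schr} and Wu \cite{Wu}, and Hu's recent computation of the canonical diagram under a Casimir annihilation condition \cite[Appendix A]{Zh}. They show that there are infinitely many relations, but do not say in which weights these lie. We do not use them in the proofs. Irreducible representations with particular socles were constructed from explicit diagrams in \cite{Pa,BP,Sc,Sh}. The idea of changing the action of $\beta$ on an injective envelope comes from \cite{Pa,BP,Hu1}, and our splitting argument is a non-commutative form of Hartshorne's connectedness theorem \cite{Ha}.

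We were not able to remove the holonomicity assumption, and we do not control the growth of the representations constructed in Theorem \ref{thm:C}. So we do not classify the socles of all supersingular representations. Nor do we exclude a characterization of $\pi(\bar\rho)$ among holonomic representations, which would bear on the locality question studied in \cite{Local}.

\subsection{Notations and preliminaries}\label{sec:not}
Let $I(1)$ be the pro-$p$ Sylow subgroup of $I$ and let $N=IZ\cup\beta IZ$. The groups $KZ$ and $N$ are the stabilizers of a vertex $o$ of the tree and of the edge $\{o,\beta o\}$, and $G=KZ*_{IZ}N$. Let $\sgn$ be the non-trivial character of $N/IZ$. As $p$ is odd, a representation of $G$ that is injective over $KZ$ is injective over $IZ$ and over $N$. We call it \emph{$K$-injective}.

By \cite[Corollary 9.11]{BP}, every admissible representation $V$ embeds in an admissible $K$-injective representation with the same $K$-socle. Every Serre weight $\tau$ is the socle of a principal series, a character or a special series \cite{BL}. Hence there is an admissible $K$-injective representation $\Omega_\tau$ of $G$ with socle $\tau$.

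Put $\mathfrak u=\mathfrak{sl}_2(\OF)$ and $U_k=\exp(p^k\mathfrak u)=K_{ek}\cap\mathrm{SL}_2(F)$ for $k\geq1$. Since $p$ is odd, $V^{U_k}=V^{K_{ek}}$. The group $U=U_1$ is uniform. Let $\Lambda=\fpbar[[U]]$, with maximal ideal $\m$. Then
\[
\gr\Lambda=\mathrm{Sym}(\mathfrak u/p\mathfrak u)\otimes_{\mathbb F_p}\fpbar
\]
is a polynomial ring in $3d$ variables, and $\exp(p^kX)-1$ has image $X^{p^{k-1}}$ in degree $p^{k-1}$. The \emph{characteristic variety} $\Ch(M)$ of a finitely generated $\Lambda$-module $M$ is the support of $\gr M$ for any good filtration. We write $\delta(M)$ for its dimension. Replacing $U$ by $U_k$ replaces $\gr\Lambda$ by its subring of $p^{k-1}$-th powers, and does not change $\Ch(M)$ as a topological space.

Put $E^i(M)=\Ext^i_\Lambda(M,\Lambda)$, viewed as a left module. We use the following standard facts.
\begin{enumerate}
\item[(D1)] If $V$ is admissible and non-zero, its dual $V^\vee$ is finitely generated over $\Lambda$, and $\dim V^{K_m}$ lies between two positive constant multiples of $p^{m\delta(V^\vee)/e}$ \cite[Proposition 2.18]{EP}. Also, $\delta(V^\vee)=0$ only if $V$ is finite-dimensional.
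\item[(D2)] $\Ch(E^i(M))$ is contained in the support of $\Ext^i_{\gr\Lambda}(\gr M,\gr\Lambda)$, and hence in $\Ch(M)$. For $M\neq0$ put $c=3d-\delta(M)$. Then $E^i(M)=0$ for $i<c$, every non-zero submodule of $E^c(M)$ has dimension $\delta(M)$, and the natural map $M\to E^c(E^c(M))$ is non-zero \cite{LvO,Ve}.
\item[(D3)] If $M$ is dual to an admissible representation of $G$, so is $E^i(M)$, with the inverse central character, and the map in (D2) is $G$-equivariant \cite[\S3]{Ko}. Here we regard $U$ as an open subgroup of $G/\varpi^{\mathbb Z}(1+\varpi\OF)$.
\end{enumerate}

Finally, $X[J]$ denotes the part of a module $X$ killed by $J$, and $\theta_X$ denotes a Brauer character.

\section{Properties of the Euler characteristic}
In this section $V$ is any infinite-dimensional admissible representation, and $b_m=\dim V^{K_m}$. By (D1), $b_{m+1}=O(b_m)$, and $b_{m'}=o(b_m)$ whenever $m-m'\to\infty$.

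\subsection{Adding one layer of the tree}

\begin{lem}\label{lem:step}
For every finite-dimensional $K$-stable $B\subset V$,
\[
\dim B^+\geq q\dim B-\chi(B)-\chi(B^+).
\]
\end{lem}
\begin{proof}
Put $r=\dim R(B)$ and $c=\dim C(B)$. By definition,
\[
\dim B^+=\dim B+(q+1)(\dim B-\dim B^\flat)-r=q\dim B-2\chi(B)-r,
\]
and $\dim(B^+)^\flat=2\dim B-\dim B^\flat+c$. Hence $\chi(B^+)=\chi(B)+r+\frac{q+1}2c\geq\chi(B)+r$. Substituting this bound for $r$ gives the result.
\end{proof}

Let $\Omega$ be an admissible $K$-injective representation of $G$. Consider the map
\[
\partial_B:\Hom_K(B,\Omega)\to\Hom_N(B^\flat,\Omega\otimes\sgn),\qquad \varphi\mapsto\varphi-\beta\varphi\beta,
\]
and put $\chi_\Omega(B)=\dim\Hom_N(B^\flat,\Omega\otimes\sgn)-\dim\Hom_K(B,\Omega)$.

\begin{lem}\label{lem:ext}
\begin{enumerate}
\item $\Ext^i_G(V,\Omega)=0$ for $i\geq2$, and $\Ext^1_G(V,\Omega)$ surjects onto $\coker\partial_B$, which has dimension at least $\chi_\Omega(B)$.
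\item Suppose that $V$ is generated by a Serre weight $\sigma$ and that $\chi_\Omega$ is unbounded above. Then for infinitely many $n$ we have $\Hom_K(R_n,\Omega)\neq0$ or $\Hom_N(C_n,\Omega\otimes\sgn)\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The chain complex of the tree gives an exact sequence
\[
0\to\mathrm{ind}_N^G(V\otimes\sgn)\to\indkzg V\to V\to0.
\]
As $\Omega$ is injective over $KZ$ and $N$, the groups $\Ext^i_G(V,\Omega)$ are computed by the two-term complex $\partial_V$, defined by the same formula as $\partial_B$. By injectivity again, $\coker\partial_{B'}\to\coker\partial_B$ is onto whenever $B\subset B'$. This proves (1).

An element of $\ker\partial_{B_n}$ commutes with $K$, and with $\beta$ on $B_{n-1}$, so it is determined by its restriction to $\sigma$. Any $B$ lies in $B_n$ for large $n$, and then
\[
\chi_\Omega(B)\leq\dim\coker\partial_{B_n}\leq\chi_\Omega(B_n)+\dim\Hom_K(\sigma,\Omega).
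\]
So $\chi_\Omega(B_n)$ is unbounded. On the other hand, $(B+\beta B)/B^\flat\simeq\Ind_{IZ}^N(\beta B/B^\flat)$. Exactness of $\Hom(-,\Omega)$ and Frobenius reciprocity therefore give
\[
\chi_\Omega(B^+)-\chi_\Omega(B)=\dim\Hom_K(R(B),\Omega)+\dim\Hom_N(C(B),\Omega\otimes\sgn),
\]
and (2) follows.
\end{proof}

\subsection{A toolbox for comparing Serre weights}
We now show that, to first order, $\chi_\Omega$ is a positive multiple of $\chi$.

\begin{lem}\label{lem:indep}
Let $X$ be a finite-dimensional module over a commutative $\fpbar$-algebra, and let $J_1,\dots,J_n$ be ideals, each with at most $g$ generators. There is a constant $C(n,g)$, depending only on $n$ and $g$, such that
\[
\sum_a\dim X[J_a]\leq\dim X+C(n,g)\max_{a\neq b}\dim X[J_a+J_b].
\]
\end{lem}
\begin{proof}
The space $X[J_a]\cap\sum_{b<a}X[J_b]$ lies in $X'[J_1\cdots J_{a-1}]$, where $X'=X[J_a]$. If $J$ has $g$ generators, they define a map $X'[JJ']\to X'[J']^{\oplus g}$ with kernel $X'[J]$. So $\dim X'[JJ']\leq\dim X'[J]+g\dim X'[J']$. Iterate this inequality and sum over $a$.
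\end{proof}

\begin{lem}\label{lem:brauer}
Let $s$ be a non-central element of $K$ or of $N$ whose image in $G/\varpi^{\mathbb Z}$ has finite order prime to $p$. Then $\theta_Y(s)=o(b_m)$, uniformly over the subspaces $Y\subset V^{K_m}$ stable under $s$ and $I$.
\end{lem}
\begin{proof}
Let $\mathfrak a=\mathfrak u$ if $s\in K$. Otherwise let $\mathfrak a$ consist of the elements of $\mathfrak u$ that are upper triangular modulo $\varpi$. The groups $A_l=\exp(p^l\mathfrak a)$ are normalized by $s$ and $I$. Put $l'=\lceil m/e\rceil$, $l=\lceil l'/2\rceil$ and $X=V^{A_{l'}}$. Then $V^{K_m}\subset X$ and $\dim X=O(b_m)$. Since $A_l/A_{l'}\simeq p^l\mathfrak a/p^{l'}\mathfrak a$, the additive group $p^l\mathfrak a$ acts on $X$, and it preserves $Y$.

The eigenvalues of $\Ad(s)$ on $\mathfrak{sl}_2(F)$ are $1,\alpha,\alpha^{-1}$, where $\alpha$ is a root of unity of order $t>1$ prime to $p$. Let $\mathfrak r$ be the image of $\Ad(s)-1$, which is a plane, and put $L=p^l(\mathfrak a\cap\mathfrak r)$.

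We first claim that $\dim X^L=o(b_m)$. Fix $n$. As $I$ is Zariski dense, there are $g_1,\dots,g_n\in I$ such that the planes $\Ad(g_a)\mathfrak r$ are distinct. Then $\Ad(g_a)L+\Ad(g_b)L\supset p^{l+c}\mathfrak a$ for $a\neq b$, with $c$ independent of $m$. Applying Lemma \ref{lem:indep} to the augmentation ideals of the groups $\Ad(g_a)L$, we get
\[
n\dim X^L\leq\dim X+C(n,2d)\dim V^{A_{l+c}}=\dim X+o(b_m).
\]
Since $n$ is arbitrary, the claim follows.

Choose generators of the maximal ideal of $\fpbar[[L]]$ which are eigenvectors for $s$. There are $2d$ of them, and each eigenvalue has exact order $t$. Raising each to a power at most $t$, we obtain $x_1,\dots,x_{2d}$ with a common eigenvalue $\lambda$ of order $t$, and
\[
\dim X[x_1,\dots,x_{2d}]\leq t^{2d}\dim X^L=o(b_m).
\]
Let $\kappa_i$ be the least dimension of $X[y_1,\dots,y_i]$ as the $y$'s range over the linear span of $x_1,\dots,x_{2d}$. This minimum is attained on a dense Zariski open set. For $i<2d$, apply Lemma \ref{lem:indep} to the ideals $(y_1,\dots,y_{i-1},z_a)$, with $y_1,\dots,y_{i-1},z_1,\dots,z_n$ generic. We obtain $n\kappa_i\leq\dim X+C(n,2d)\kappa_{i+1}$ for every $n$. As $\kappa_{2d}=o(b_m)$, descending induction gives $\kappa_1=o(b_m)$.

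Thus there is $x\in\fpbar[[L]]$ with $sxs^{-1}=\lambda x$ and $\dim X[x]=o(b_m)$. Take Brauer characters in the exact sequence
\[
0\to Y[x]\to Y\xrightarrow{x}Y\to Y/xY\to0.
\]
Writing $\tilde\lambda\neq1$ for the lift of $\lambda$, we find $|1-\tilde\lambda|\,|\theta_Y(s)|\leq2\dim Y[x]\leq2\dim X[x]$.
\end{proof}

\begin{prop}\label{prop:equi}
Let $\Omega$ be admissible and $K$-injective. Uniformly for $K$-stable $B\subset V^{K_m}$,
\[
\chi_\Omega(B)=\frac{\dim\Omega^{I(1)}}{q^2-1}\,\chi(B)+o(b_m).
\]
\end{prop}
\begin{proof}
The number $\dim\Hom_K(B,\Omega)$ depends only on the semisimplification of $B$. The space $\Omega^{K_1}$ is a projective $\mathrm{GL}_2(\Fq)$-module, of dimension $q\dim\Omega^{I(1)}$. So $\dim\Hom_K(B,\Omega)$ is the inner product of $\theta_B$ and $\theta_{\Omega^{K_1}}$. Every $p$-regular element lifts to an element of the same order. By Lemma \ref{lem:brauer} the non-central elements contribute $o(b_m)$, while the $q-1$ central ones contribute
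\[
\frac{(q-1)\,q\dim\Omega^{I(1)}}{|\mathrm{GL}_2(\Fq)|}\dim B=\frac{\dim\Omega^{I(1)}}{q^2-1}\dim B.
\]
The same argument applies to the group $N/\varpi^{\mathbb Z}I(1)$, of order $2(q-1)^2$, and gives
\[
\dim\Hom_N(B^\flat,\Omega\otimes\sgn)=\frac{\dim\Omega^{I(1)}}{2(q-1)}\dim B^\flat+o(b_m).
\]
Subtracting proves the proposition.
\end{proof}

\section{Positivity of the Euler characteristic}\label{sec:pos}

\subsection{The characteristic variety and the ends of the tree}
For an end $\eta$ of the tree let $P_\eta$ be the Borel subgroup fixing it, and let $\mathfrak b_\eta=\mathfrak u\cap\mathrm{Lie}(P_\eta)$. Let $\Sigma_\eta\subset\mathrm{Spec}(\gr\Lambda)$ be the linear subspace on which $\mathfrak b_\eta$ vanishes. We say that an end or a vertex lies \emph{beyond} a vertex $y$ if the path to it from $o$ contains $y$.

If $y$ is at distance $i\geq1$ from $o$, then $K_i$ acts transitively on the ends beyond $y$. In particular $\mathfrak b_\eta$ modulo $p\mathfrak u$, and hence $\Sigma_\eta$, depends only on the first $e$ steps towards $\eta$. For a neighbor $x$ of $o$, let $\Sigma_x$ be the finite union of the $\Sigma_\eta$ with $\eta$ beyond $x$. Ends $\eta,\eta'$ beyond different neighbors satisfy $\mathfrak b_\eta+\mathfrak b_{\eta'}=\mathfrak u$. Therefore
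\begin{equation}\label{eq:disjoint}
\Sigma_x\cap\Sigma_{x'}=\{0\}\qquad(x\neq x').
\end{equation}
The group $K$ permutes the $q+1$ cones $\Sigma_x$ as it permutes the neighbors of $o$.

For a holonomic $V$, let $\psi_m\geq0$ be the maximum of $\chi(B)$ over the $K$-stable subspaces $B\subset V^{K_m}$. Theorem \ref{thm:A} asserts that $\psi_m$ is not $o(b_m)$. We prove it by means of three lemmas.

\begin{lem}\label{lem:support}
Let $V$ be holonomic and infinite-dimensional, put $M=V^\vee$, and assume $\psi_m=o(b_m)$. Then $\delta(M)=d$, and every $d$-dimensional component of $\Ch(M)$ lies in $\bigcup_x\Sigma_x$.
\end{lem}
\begin{proof}
\emph{Step 1: dimension counts.} Put $B=V^{K_m}$, and $B_z=gB$ for a vertex $z=go$. Let $B^{(j)}$ be the result of applying the operation $+$ to $B$ a total of $j$ times. It is the sum of the $B_z$ for $z$ within distance $j$ of $o$, and it lies in $V^{K_{m+j}}$. For fixed $j$, Lemma \ref{lem:step} gives
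\[
b_{m+j}\geq\dim B^{(j)}\geq q^jb_m-o(b_m).
\]
With (D1) this forces $\delta(M)\geq d$. So $\delta(M)=d$, and $b_m/q^m$ lies between two positive constants.

From now on let $m\to\infty$ along a sequence on which $b_m/q^m$ tends to its upper limit and $m$ is constant modulo $e$. For each fixed $j$ we then have
\begin{equation}\label{eq:tight}
b_{m+j}=q^jb_m+o(q^m),\qquad\dim B^{(j)}=q^jb_m+o(q^m).
\end{equation}
Lemma \ref{lem:step} also gives $\chi(B)\geq qb_m-b_{m+1}-\psi_{m+1}\geq-o(q^m)$. Equivalently,
\begin{equation}\label{eq:edge}
b_m-\dim B^\flat\leq\frac{q-1}{q+1}\,b_m+o(q^m).
\end{equation}

\emph{Step 2: an approximate decomposition.} Let $\nu=(q+1)q^{e-1}$, fix $s$ with $p^s>\nu$, and put $i=es$. Let $j\geq i$ be such that $e$ divides $m+j$, and define $k$ by $e(k+s)=m+j$. Put $W=V^{K_{m+j}}=V^{U_{k+s}}$. For large $m$, the group $U_k$ acts on $W$ through the abelian group $p^k\mathfrak u/p^{k+s}\mathfrak u$.

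For a vertex $y$ at distance $i$ from $o$, let $W_y\subset W$ be the sum of the $B_z$ with $z$ beyond $y$ and within distance $j$ of $o$. It is stable under $K_i\supset U_k$. Adding the vertices $z$ one at a time and using \eqref{eq:edge}, we get
\[
\dim W_y\leq b_m+(q+\dots+q^{j-i})(b_m-\dim B^\flat)\leq\Big(1+\frac{q^{j-i+1}}{q+1}\Big)b_m+o(q^m).
\]
There are $(q+1)q^{i-1}$ vertices $y$, so
\[
\sum_y\dim W_y\leq\dim W+(q+1)q^{i-1}b_m+o(q^m).
\]
Moreover $B^{(j)}=B^{(i)}+\sum_yW_y$. By \eqref{eq:tight}, the kernel and the cokernel of
\begin{equation}\label{eq:sum}
\bigoplus_yW_y\to W
\end{equation}
have dimension at most $C_1q^m$ for large $m$, where $C_1$ does not depend on $j$.

We claim that if $\eta$ is an end beyond $y$, then $P_\eta\cap U_k$ fixes $W_y$. Let $z$ be one of the vertices defining $W_y$, and choose $h\in K_i$ such that $h\eta$ is beyond $z$. The group $P_{h\eta}\cap K_m$ fixes $B_z$. Indeed, after conjugation by $K$, this says that the lower triangular matrices in $K_m$ lie in $aK_ma^{-1}$ for $a=\mathrm{diag}(\varpi^t,1)$ and $t\geq0$. Now let $g\in P_\eta\cap U_k$, so that $g\in K_{m+j-i}$. Then $hgh^{-1}$ lies in $P_{h\eta}\cap K_m$ and is congruent to $g$ modulo $K_{m+j}$. This proves the claim.

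\emph{Step 3: the rank of an operator.} Suppose that a $d$-dimensional component $Y$ of $\Ch(M)$ lies in no $\Sigma_\eta$. Choose ends $\eta_1,\dots,\eta_\nu$, one beyond each vertex at distance $e$ from $o$. Choose $X_a\in\mathfrak b_{\eta_a}$ which does not vanish identically on $Y$. Then $P=X_1\cdots X_\nu\in\gr\Lambda$ does not vanish identically on $Y$. Let $\m_k$ be the maximal ideal of $\fpbar[[U_k]]$, and put
\[
J=\m_k^{\nu+1},\qquad Q=\prod_{a=1}^\nu\big(\exp(p^kX_a)-1\big).
\]
Since $p^s\geq\nu+1$, we have $V[J]\subset W$, so $V[J]=W[J]$. We estimate the rank of $Q$ on this space in two ways.

Let $\eta$ be an end beyond $y$. For some $a$ we can write $X_a=X'+pX''$ with $X'\in\mathfrak b_\eta$ and $X''\in\mathfrak u$. By the claim in Step 2, the factor $\exp(p^kX_a)-1$ acts on $W_y$ as $(\exp(p^kX'')-1)^p\in\m_k^2$. Hence $Q$ kills $W_y[J]$ for every $y$. The image of $J$ in $\fpbar[U_k/U_{k+s}]$ has at most $g$ generators, where $g$ depends only on $F$. The cokernel of $\bigoplus_yW_y[J]\to W[J]$ has dimension at most that of the cokernel of \eqref{eq:sum} plus $g$ times that of its kernel. So the rank of $Q$ on $V[J]$ is at most $(g+1)C_1q^m$.

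On the other hand, the dual $M/JM$ of $V[J]$ surjects onto $M/\m^{(\nu+1)p^{k-1}}M$. The transpose of $Q$ has symbol $\pm P^{p^{k-1}}$, of degree $\nu p^{k-1}$. Its rank is therefore at least that of $P^{p^{k-1}}$ on the part of $\gr M$ of degree less than $p^{k-1}$, for the $\m$-adic filtration. The quotient of $\gr M$ by its $P$-power torsion has $Y$ in its support. Its Hilbert function shows that the rank is at least $c_2p^{kd}=c_2q^{m+j-i}$, where $c_2>0$ is independent of $m$ and $j$.

We conclude that $c_2q^{j-i}\leq(g+1)C_1$ for arbitrarily large $j$, which is absurd.
\end{proof}

\begin{lem}\label{lem:split}
Let $M$ be a finitely generated $\Lambda$-module with $\Ch(M)\subset\bigcup_x\Sigma_x$. For large $c$ there is a decomposition of $\Lambda$-modules $\m^cM=\bigoplus_xM_x$ with $\Ch(M_x)\subset\Sigma_x$.
\end{lem}
\begin{proof}
Choose $c\geq0$ such that the local cohomology modules $H^0$ and $H^1$ of $\gr M$ at the origin vanish in degrees $\geq c$. Put $\m^t=\Lambda$ for $t\leq0$. For $n\geq1$ consider the graded ring and module
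\[
\Lambda(n)=\bigoplus_{t\in\mathbb Z}\m^t/\m^{t+n},\qquad M(n)=\bigoplus_{t\in\mathbb Z}\m^tM/\m^{t+n}M.
\]
Since $\gr\Lambda$ is commutative, $\mathrm{ad}(u)$ raises the filtration by $2$ for $u\in\m$. As $\mathrm{ad}(u^{p^a})=\mathrm{ad}(u)^{p^a}$, the class of $u^{p^a}$ in degree $p^a$ is central in $\Lambda(n)$ once $p^a\geq n$. Letting $u$ run over lifts of a basis of $\m/\m^2$, we obtain a central action on $M(n)$ of a polynomial ring $S_a$. We identify $S_a$ with the ring of $p^a$-th powers in $\gr\Lambda$.

The $S_a$-module $M(n)$ has a finite filtration whose quotients have degree $t$ parts
\[
\gr_tM,\ \dots,\ \gr_{t+n-1}M.
\]
So it is finitely generated and supported on $\bigcup_x\Sigma_x$, and its local cohomology $H^0$ and $H^1$ vanishes in degrees $\geq c$. In these degrees, $M(n)$ thus equals its module of sections over the complement of the origin. By \eqref{eq:disjoint}, that module is the direct sum of its parts supported on the various $\Sigma_x$.

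We obtain decompositions of $\m^tM/\m^{t+n}M$ for all $t\geq c$ and all $n$. They do not depend on $a$ and are respected by $S_a$-linear maps. In particular they are compatible with the action of $\Lambda$ and with the natural maps that lower $n$ or $t$. Taking $t=c$ and passing to the limit over $n$ gives $\m^cM=\bigoplus_xM_x$. The case $n=1$ shows that $\gr M_x$, for the induced filtration, is supported on $\Sigma_x$.
\end{proof}

\begin{lem}\label{lem:induced}
Assume $d\geq2$. Let $V$ be irreducible and admissible, put $M=V^\vee$, and suppose that $\delta(M)=d$ and that every $d$-dimensional component of $\Ch(M)$ lies in $\bigcup_x\Sigma_x$. Then $V$ is a subquotient of a principal series.
\end{lem}
\begin{proof}
\emph{Step 1: the double dual splits.} Put $M'=E^{2d}(M)$ and $M''=E^{2d}(M')$. By (D2) and (D3), $M''$ is dual to a holonomic representation $W$ which surjects onto $V$.

The module $\gr M$ has codimension $2d$ over a polynomial ring. So the support of $\Ext^{2d}_{\gr\Lambda}(\gr M,\gr\Lambda)$ is the union of the $d$-dimensional components of $\Ch(M)$. Hence $\Ch(M')\subset\bigcup_x\Sigma_x$, and Lemma \ref{lem:split} gives $\m^cM'=\bigoplus_xM'_x$. Because $2d+1<3d$, the functors $E^{2d}$ and $E^{2d+1}$ vanish on the finite-dimensional module $M'/\m^cM'$. Therefore
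\[
M''=\bigoplus_xM''_x,\qquad M''_x=E^{2d}(M'_x),\qquad\Ch(M''_x)\subset\Sigma_x.
\]

By (D2), $M''$ has no non-zero finite-dimensional submodule over $U$, hence none over any $U_k$. By \eqref{eq:disjoint}, there is thus no non-zero $\fpbar[[U_k]]$-linear map $M''_x\to M''_{x'}$ for $x\neq x'$. For the same reason, $M''_x$ is the largest submodule of $M''$ with characteristic variety in $\Sigma_x$. It follows that the corresponding projections $e_x$ of $W$ are central idempotents of the ring $\mathcal E=\bigcup_k\End_{U_k}(W)$, and that $ge_xg^{-1}=e_{gx}$ for $g\in K$.

\emph{Step 2: a compact $G$-space.} Let $\mathcal X$ be the profinite set whose compact open subsets are the central idempotents of $\mathcal E$. Conjugation makes $G$ act continuously on $\mathcal X$, with $Z$ acting trivially, and $W$ is the space of sections of a $G$-equivariant sheaf on $\mathcal X$. The $e_x$ define a $K$-equivariant map from $\mathcal X$ to the set of neighbors of $o$. In particular $\mathrm{SL}_2(\OF)$ has no fixed point in $\mathcal X$.

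The image of a non-zero $U_k$-invariant idempotent contains a non-zero $U_k$-fixed vector. So the number of $U_k$-orbits in $\mathcal X$ is at most $\dim W^{U_k}=O(p^{kd})$. Hence $G$ has finitely many orbits, each compact and open. By \cite[\S2.23]{BZ}, $W$ is a finite direct sum of representations $\Ind_H^GW_\xi$, where $H$ is the stabilizer of a point $\xi\in\mathcal X$ and $W_\xi$ is the stalk.

\emph{Step 3: the stabilizers.} Let $\mathfrak h\subset\mathfrak{sl}_2(F)$ be the $\Qp$-Lie algebra of $H\cap\mathrm{SL}_2(F)$. The orbit count gives $[U:U_k(H\cap U)]=O(p^{kd})$, so $\dim_{\Qp}\mathfrak h\geq2d$. If $\mathfrak h=\mathfrak{sl}_2(F)$, then $H$ is open and cocompact. It then has finite index and contains $\mathrm{SL}_2(F)$, contrary to Step 2. So $\mathfrak h$ is a proper subalgebra.

As $G/H$ is compact, so is the set of conjugates of $\mathfrak h$ in the Grassmannian of $\Qp$-subspaces. This set contains the limit of $\Ad(\mathrm{diag}(p^n,1))\mathfrak h$, which is graded for the root decomposition. After conjugation we may thus write $\mathfrak h=\mathfrak h_+\oplus\mathfrak h_0\oplus\mathfrak h_-$. Viewing the three summands as $\Qp$-subspaces of $F$, we have $\mathfrak h_+\mathfrak h_-\subset\mathfrak h_0$ and $\mathfrak h_0\mathfrak h_\pm\subset\mathfrak h_\pm$.

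Suppose that $\mathfrak h_+$ and $\mathfrak h_-$ are both non-zero. The inclusions above show that the three summands have the same dimension, which is at least $2d/3>d/2$. Then $\mathfrak h_0$ generates the field $F$, so $\mathfrak h_+=F$ and $\mathfrak h$ is not proper. This is a contradiction, so one of $\mathfrak h_\pm$ vanishes, and $\mathfrak h$ is a Borel subalgebra.

Since $H$ normalizes $\mathfrak h$ and contains $Z$, it is an open subgroup of a Borel subgroup $P$. It is cocompact, so it has finite index in $P$. Thus $\Ind_H^GW_\xi=\Ind_P^GY$ for a smooth representation $Y$ of $P$. We have
\[
(q+1)q^{m-1}\dim Y^{P\cap K_m}=\dim(\Ind_P^GY)^{K_m}=O(q^m),
\]
so $Y$ is finite-dimensional. The unipotent radical of $P$ therefore acts trivially on $Y$, and $Y$ is a successive extension of characters. Hence $W$ is a successive extension of principal series, and $V$ is a subquotient of one of them.
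\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A supersingular representation is infinite-dimensional and is not a subquotient of a principal series \cite{BL}. By Lemmas \ref{lem:support} and \ref{lem:induced}, we cannot have $\psi_m=o(b_m)$.
\end{proof}

\begin{rem}
The assumption $F\neq\Qp$ entered only through the inequality $2d+1<3d$. Holonomicity is what makes the lower bound of Lemma \ref{lem:step} nearly sharp in \eqref{eq:tight}.
\end{rem}

\subsection{The Serre weights of the relations}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Omega\neq0$ be admissible and $K$-injective. Then $\Omega^{I(1)}\ne0$, so $\chi_\Omega$ is unbounded above by Theorem \ref{thm:A} and Proposition \ref{prop:equi}. Part (2) follows from Lemma \ref{lem:ext}(1). By Lemma \ref{lem:ext}(2),
\begin{equation}\label{eq:rel}
\Hom_K(R_n,\Omega)\oplus\Hom_N(C_n,\Omega\otimes\sgn)\neq0\quad\text{for infinitely many }n.
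\end{equation}
Take $\Omega=\Omega_\tau$. For these $n$, Frobenius reciprocity gives a non-zero map $R_n\oplus\Ind_I^KC_n\to\Omega_\tau$. Its image contains the socle $\tau$, which proves (1).
\end{proof}

\begin{conc}\label{conc:top}
Let $V$ and $\Omega$ be as in Theorem \ref{thm:B}. Let $x_1,\dots,x_c$ be commuting locally nilpotent $G$-endomorphisms of $\Omega$ which form a regular sequence on $\Omega^\vee$. Then $\Ext^{c+1}_G(V,\Omega[x_1,\dots,x_c])\neq0$.
\end{conc}
\begin{proof}
The Koszul complex on $\Omega$ resolves $\Omega[x_1,\dots,x_c]$. By Lemma \ref{lem:ext}(1), the group in question is the quotient of $\Ext^1_G(V,\Omega)$ by the images of the $x_i$. Choose $B$ with $\chi_\Omega(B)>0$. Then $\coker\partial_B$ is a non-zero finite-dimensional quotient of $\Ext^1_G(V,\Omega)$. The $x_i$ act on it as commuting nilpotent operators, so their images do not span it.
\end{proof}

This is the situation in which $\Omega$ is a space of mod $p$ automorphic forms localized at a maximal ideal, and the $x_i$ are a regular sequence of Hecke operators in that ideal. Apart from the central character, no relation between $V$ and the maximal ideal is required.

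\section{Construction of irreducible quotients with a prescribed socle}\label{sec:quot}

\subsection{Altering a relation}
Let $F\neq\Qp$ and let $V_1,\dots,V_r$ be as in Theorem \ref{thm:C}(2). Fix surjections $\Phi_i:\indkzg\sigma_i\to V_i$ which kill the image of $T$, and non-zero vectors $v_i\in\sigma_i\subset V_i$. When $V_i\simeq V_j$ we identify the two and make the same choices for both.

Embed $V_i$ in an admissible $K$-injective representation $\Omega_i$ with the same socle. Put $\Omega=\bigoplus_i\Omega_i$ and $\Omega_{r+1}=\Omega_1$. If $u$ is an $I$-equivariant automorphism of $\Omega$, then $\beta'=u\beta u^{-1}$ is an involution which normalizes the action of $I$ in the same way as $\beta$. Since $G=KZ*_{IZ}N$, letting $\beta$ act by $\beta'$ defines a new admissible representation $\Omega'$ of $G$, with the same restriction to $KZ$. Let $\Phi'_i:\indkzg\sigma_i\to\Omega'$ be the map induced by the inclusion of $\sigma_i$.

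\begin{prop}\label{prop:alter}
Let $A\subset\Omega$ be a finite-dimensional subspace. There are an automorphism $u$ and elements $\xi_i\in\ker\Phi_i$ such that:
\begin{enumerate}
\item $\beta'=\beta$ on $A$;
\item $\Phi'_i(\xi_i)$ is a non-zero vector of $\Omega_{i+1}$;
\item $\Phi'_j(\xi_i)=0$ if $j>i$ and $V_j\simeq V_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Enlarge $A$ so that it is $N$-stable and contains $\Omega^{I(1)}$. Write $B_{i,n}$ for the spaces $B_n$ attached to $\sigma_i\subset V_i$. By \eqref{eq:rel}, we can choose integers $n_i\geq1$, with $n_{i+1}\geq n_i+2$ for $i<r$, such that
\[
A\cap\bigoplus_iV_i\subset\bigoplus_iB_{i,n_i}
\]
and such that for each $i$, writing $B=B_{i,n_i}$, one of the following holds.

\emph{Vertex case: there is a non-zero $K$-map $\varphi:R(B)\to\Omega_{i+1}$.} Extend $\varphi$ to $\Ind_I^K(\beta B/B^\flat)$ by injectivity. Put $D_i=B+\beta B$, so that $D_i/B=\beta B/B^\flat$. By Frobenius reciprocity there is an $I$-map $\epsilon_i:D_i\to\Omega_{i+1}$, vanishing on $B$, with $\varphi(\sum_gg\otimes y_g)=\sum_gg\epsilon_i(y_g)$.

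\emph{Edge case: there is a non-zero $N$-map $C(B)\to\Omega_{i+1}\otimes\sgn$.} Put $D_i=(B^+)^\flat$ and let $\epsilon_i:D_i\to\Omega_{i+1}$ be the resulting $I$-map. It vanishes on $B+\beta B$, and $\epsilon_i\beta=-\beta\epsilon_i$.

In both cases $\epsilon_i$ kills $B_{i,n_i}$. So there is an $I$-map $A+\bigoplus_iD_i\to\Omega$ which is zero on $A$ and equals $\epsilon_i$ on $D_i$. Extend it to $\epsilon\in\End_I(\Omega)$, and put $u=1+\epsilon$. The map $u$ is the identity on $\Omega^{I(1)}$, so it is injective. It preserves the finite-dimensional spaces $\Omega^{K_m}$, so it is bijective. Property (1) holds because $A$ is $\beta$-stable and killed by $\epsilon$.

Similarly $\beta'=\beta$ on $B_{i,n_i-1}$. By induction on the radius, $\Phi'_i$ and $\Phi_i$ agree on the functions supported in the ball of radius $n_i$. In the edge case $\beta'=\beta$ on $B_{i,n_i}$, and they agree up to radius $n_i+1$.

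In the vertex case, choose $\sum_gg\otimes\beta b_g\in R(B)$, with $g\in K$ and $b_g\in B$, whose image $w$ under $\varphi$ is non-zero. Then $b=\sum_gg\beta b_g$ lies in $B$. Lift $b_g$ and $b$ to functions $\tilde b_g$ and $\tilde b$ of radius at most $n_i$, and put $\xi_i=\sum_gg\beta\tilde b_g-\tilde b\in\ker\Phi_i$. As $\beta'b_g=\beta b_g+\epsilon_i(\beta b_g)$, we get $\Phi'_i(\xi_i)=w$.

In the edge case, choose $y\in D_i$ such that $w=\epsilon_i(y)$ is non-zero and $I(1)$-invariant. Then $\epsilon$ kills $w$ and $\beta w$, so
\[
\beta'y=u\beta(y-w)=u(\beta y-\beta w)=\beta y-2\beta w.
\]
Both $y$ and $\beta y$ lie in $B^+$. Lift them to functions $\tilde y$ and $\tilde z$ of radius at most $n_i+1$. Then $\xi_i=\beta\tilde y-\tilde z$ lies in $\ker\Phi_i$, and $\Phi'_i(\xi_i)=-2\beta w$.

This proves (2). Finally, $\xi_i$ has radius at most $n_i+2$, which is at most $n_j$ for $j>i$. So $\Phi'_j(\xi_i)=\Phi_j(\xi_i)=0$ when $V_j\simeq V_i$, proving (3).
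\end{proof}

\subsection{Irreducibility}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We begin with (2). Put $S_i=\soc_KV_i$ and $S=\bigoplus_iS_i=\soc_K\Omega$. Let $\mathcal A\subset\End_{\fpbar}(S)$ be the product of the algebras $\End_{\fpbar}(S_i)$, with one factor for each isomorphism class among the $V_i$, acting diagonally on the summands in that class.

By admissibility $\End_G(V_i)=\fpbar$. By the Jacobson density theorem, there are finitely many elements of $\fpbar[G]$ whose restrictions to $S$ form a basis of $\mathcal A$. Every element of $G$ is a word in $KZ$ and $\beta$. So we can choose a finite-dimensional $A\subset\Omega$ such that, whenever $\beta'=\beta$ on $A$, these finitely many elements act on $S$ as before and each $\Phi'_i$ still kills the image of $T$. Apply Proposition \ref{prop:alter} to this $A$.

Let $X$ be a non-zero $G$-subrepresentation of $\Omega'$. Then $X\cap S$ is a non-zero $\mathcal A$-module. It therefore contains a non-zero vector $\sum_jc_jv_j$, where $j$ runs over one isomorphism class. This vector generates the image of $\sum_jc_j\Phi'_j$, which thus lies in $X$.

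Let $i$ be the least index with $c_i\neq0$. By Proposition \ref{prop:alter}(2) and (3), the vector
\[
\sum_jc_j\Phi'_j(\xi_i)=c_i\Phi'_i(\xi_i)
\]
is a non-zero element of $X\cap\Omega_{i+1}$. Its $K$-span meets $S_{i+1}$, so $X$ contains $S_{i+1}$ by the action of $\mathcal A$. Repeating the argument with $v_{i+1}$, and going around the indices cyclically, we find that $X\supset S$.

Hence the subrepresentation $V'$ of $\Omega'$ generated by $S$ is irreducible. It is admissible and its $K$-socle is $S$. It is a quotient of $\indkzg\sigma_1/(T)$ through $\Phi'_1$, so it is supersingular. This proves (2).

For (1), take $r=1$ and let $\Phi=\Phi_1$ be the given surjection onto $V$. Enlarge $A$ so that $\Phi'$ also kills a finite set of generators of $L$. We obtain an irreducible admissible supersingular quotient $V'$ of $\indkzg\sigma/L$ with socle $S$, and an element $\xi\in\ker\Phi$ with $\Phi'(\xi)\neq0$. Now add $\xi$ to the generators of $L$ and repeat, keeping the same elements of $\fpbar[G]$ throughout. This produces an infinite sequence of such quotients with pairwise distinct kernels.

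An isomorphism between two of these quotients restricts to an automorphism of their common socle $S$. This automorphism commutes with $\mathcal A=\End_{\fpbar}(S)$, so it is a scalar. Since $\sigma\subset S$, the two kernels are then equal. The quotients are therefore pairwise non-isomorphic.
\end{proof}

\end{document}
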